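# Quantitative piecewise rigidity and the linearization of Griffith fracture in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Friesecke–James–Müller rigidity estimate to deformations with arbitrary cracks, in every dimension. After adding cuts of arbitrarily small area, a deformation is close to a rigid motion on each piece of a partition, with an error linear in the elastic strain. We deduce the piecewise Korn inequality in every dimension. We also derive the linear Griffith energy as the Γ-limit of nonlinear Griffith energies, without any regularizing term. Results of this kind were known only in the plane. The starting point is the treatment of small jump sets by cores and weak Jacobians due to De Luca, Scala and Van Goethem.

## 1. Introduction

Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, and write $\mathcal H=\mathcal H^{d-1}$. The space $GSBV^p(\Omega)$ consists of the $GSBV$ maps $y:\Omega\to\mathbb R^d$ with $\nabla y\in L^p$ and with jump set satisfying $\mathcal H(J_y)<\infty$. The space $GSBD^p$ is its analogue for the symmetric gradient $e(u)$; see [1, 8]. Throughout,
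$$f=\operatorname{dist}(\nabla y,SO(d)).$$
A *rigid motion* is a map $Rx+b$ with $R\in SO(d)$. An *infinitesimal rigid motion* is an affine map with skew gradient. For a Caccioppoli partition $\mathcal P=(P_j)$ of $\Omega$, put $\partial\mathcal P=\Omega\cap\bigcup_j\partial^*P_j$.

### Previous results

Without cracks, Friesecke, James and Müller [17] proved that $\|\nabla y-R\|_{L^2}\le C\|f\|_{L^2}$ for some rotation $R$. With cracks and $f=0$, Chambolle, Giacomini and Ponsiglione [5] proved that $y$ is piecewise rigid. When both strain and cracks are present, the best results I know of are the following.

* **Nonlinear rigidity.** Friedrich and Schmidt [15] proved a quantitative piecewise estimate for $d=2$. It assumes a bound on $\nabla y$ and holds for a modification of $y$.
* **Linear rigidity.** Friedrich [11] proved a piecewise Korn inequality for $d=2$. Friedrich and Solombrino [16] refined it, again for $d=2$, so that little new boundary is created. In every dimension, Korn-type inequalities are known for *small* jump sets, by Chambolle–Conti–Francfort [3] and Cagnetti–Chambolle–Scardia [2].
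* **Linearization.** Friedrich [10] derived the linear Griffith energy for $d=2$. For $d\ge3$, the known results add a second-gradient term [12] or, for voids, a curvature term [13]. The recent paper [14] also uses a second-gradient term.

The higher-dimensional estimates are described as "currently out of reach" in both [11] and [12]. We prove them here.

### New results

**Theorem 1 (piecewise rigidity).** Let $1\le q<p<\infty$ and $\theta\in(0,1)$. There is $C=C(\Omega,p,q,\theta)$ with the following property. For every $y\in GSBV^p(\Omega)$ there are a Caccioppoli partition $\mathcal P$ and rigid motions $a_j$ such that
$$\mathcal H(\partial\mathcal P\setminus J_y)\le\theta\,(1+\mathcal H(J_y)),$$
and $w=y-\sum_ja_j1_{P_j}$ belongs to $SBV^q\cap L^\infty$, with
$$\|w\|_{L^\infty(\Omega)}+\|\nabla w\|_{L^q(\Omega)}\le C\,\|\operatorname{dist}(\nabla y,SO(d))\|_{L^p(\Omega)}.$$

I do not decide the endpoint $q=p$, which is also left open in the planar linear case [11]. For small cracks the exponent $p$ is attained. For a Borel set $J$, define the open set
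$$U_\eta(J)=\{x\in\mathbb R^d:\ \mathcal H(J\cap B(x,r))>\eta r^{d-1}\text{ for some }r>0\}.$$
By Vitali's covering lemma,
$$U_\eta(J)\subset\bigcup_iB(x_i,r_i)\quad\text{with}\quad\sum_i r_i^{d-1}\le5^{d-1}\mathcal H(J)/\eta.\tag{1}$$

**Theorem 2 (small cracks).** Let $1<p<\infty$. There are $\eta,C>0$, depending on $p$ and $\Omega$ and invariant under translations and dilations of $\Omega$, with the following property. For every $y\in GSBV^p(\Omega)$ there are $v\in W^{1,p}(\Omega;\mathbb R^d)$ and a rigid motion $a=Rx+b$ such that $v=y$ a.e. in $\Omega\setminus U_\eta(J_y)$ and
$$\|\nabla v-R\|_{L^p(\Omega)}+(\operatorname{diam}\Omega)^{-1}\|v-a\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}.$$

By (1), it follows that $\|\nabla y-R\|_{L^p(\Omega\setminus\omega)}\le C\|f\|_{L^p(\Omega)}$ for a set $\omega$ of perimeter at most $C\mathcal H(J_y)$. This is the nonlinear counterpart of [2].

**Theorem 3 (piecewise Korn inequality).** Theorem 1 holds for $u\in GSBD^p(\Omega)$ in place of $y$, with infinitesimal rigid motions $a_j$ and with $C\|e(u)\|_{L^p(\Omega)}$ on the right-hand side.

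For the last result, let $W:\mathbb R^{d\times d}\to[0,\infty]$ be Borel, and $C^2$ near $I$. Assume that $W(I)=0$, that $W(RF)=W(F)$ for $R\in SO(d)$, and that $W\ge c\operatorname{dist}^2(\cdot,SO(d))$ with $c>0$. Put $\mathbb C=D^2W(I)$. For $y\in GSBV^2(\Omega)$ and $u\in GSBD^2(\Omega)$, set
$$\mathcal E_\varepsilon(y)=\frac1{\varepsilon^2}\int_\Omega W(\nabla y)+\mathcal H(J_y),\qquad \mathcal E(u,\mathcal P)=\frac12\int_\Omega\mathbb Ce(u):e(u)+\mathcal H(J_u\cup\partial\mathcal P).$$
Thus $\mathcal E(u):=\mathcal E(u,\{\Omega\})$ is the linear Griffith energy.

Fix $\varepsilon_n\to0$. In the spirit of [10], write $y_n\rightsquigarrow(u,\mathcal P)$ if there are rigid motions $a_j^n$ such that
$$\frac{(a_j^n)^{-1}\circ y_n-\mathrm{id}}{\varepsilon_n}\to u\ \text{ in measure on }P_j,\qquad\frac{\|a_i^n-a_j^n\|_{L^\infty(\Omega)}}{\varepsilon_n}\to\infty\ \text{ for }i\ne j.$$

**Theorem 4 (linearization).**

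1. If $\sup_n\mathcal E_{\varepsilon_n}(y_n)<\infty$, then a subsequence satisfies $y_n\rightsquigarrow(u,\mathcal P)$ for some $u\in GSBD^2(\Omega)$ and some Caccioppoli partition $\mathcal P$.
2. If $y_n\rightsquigarrow(u,\mathcal P)$, then $\mathcal E(u,\mathcal P)\le\liminf\mathcal E_{\varepsilon_n}(y_n)$.
3. For every $(u,\mathcal P)$ there are $y_n\rightsquigarrow(u,\mathcal P)$ with $\mathcal E_{\varepsilon_n}(y_n)\to\mathcal E(u,\mathcal P)$.
4. Let $D\subset\Omega$ be open with Lipschitz boundary, and let $g\in W^{1,\infty}(\Omega;\mathbb R^d)$. Then
$$\inf\{\mathcal E_\varepsilon(y):y=\mathrm{id}+\varepsilon g\text{ on }D\}\ \longrightarrow\ \min\{\mathcal E(u):u=g\text{ on }D\}.$$
Along a subsequence, almost minimizers converge to a pair $(u,\mathcal P)$ in which $u$ is a minimizer.

### Method

To detect vortices of $\mathbb S^1$-valued $SBV$ maps, De Luca, Scala and Van Goethem [9] enclose a small jump set in balls of controlled total size and treat these as cores. They then use the Jacobian in divergence form, which retains the degree without any energy bound inside the cores.

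We apply this idea to deformations, although we use no theorem of [9]. Slicing, as in [3], shows only that $y$ does not stretch most segments. We fill in the cores and use the weak Jacobian identity to construct an inverse map. Slicing the inverse shows that $y$ does not compress most segments either. This gives Theorem 2.

Large cracks require a second idea. Two rigid motions with different rotations can nearly agree only close to an affine subspace of codimension two. Thin tubes around such subspaces have small perimeter, so they can be cut out. Outside the tubes, control of displacements gives control of rotations. A bisection argument shows that the resulting losses grow subexponentially in the number of scales.

## 2. Tools

We write $Mf$ for the maximal function of $f$ extended by zero, and $f_B$ for the mean of $f$ over $B$. We use the following facts.

**(T0)** If an affine map satisfies $|a|\le t$ on a subset of $B(x,r)$ of measure at least $cr^d$, then $\sup_{B(x,r)}|a|+r|\nabla a|\le C(c,d)\,t$.

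**(T1)** [17, 7] For $1<p<\infty$ and $v\in W^{1,p}(\Omega;\mathbb R^d)$, there is $R\in SO(d)$ with $\|\nabla v-R\|_p\le C\|\operatorname{dist}(\nabla v,SO(d))\|_p$.

**(T2)** [1, Theorems 4.7, 4.8, 4.19] Let $q>1$. Let $w_n\in SBV^q$, and let $\mathcal P^n$ be Caccioppoli partitions ordered by volume. Suppose that $\|w_n\|_\infty+\|\nabla w_n\|_q+\mathcal H(J_{w_n}\cup\partial\mathcal P^n)$ is bounded. Then, along a subsequence, $w_n\to w\in SBV^q$ a.e., $\nabla w_n\rightharpoonup\nabla w$ in $L^q$, and $1_{P_j^n}\to1_{P_j}$ a.e. for a Caccioppoli partition $\mathcal P$. For open $O\subset\Omega$,
$$\mathcal H(O\cap(J_w\cup\partial\mathcal P))\le\liminf\mathcal H(O\cap(J_{w_n}\cup\partial\mathcal P^n)).$$
This inequality is Ambrosio's theorem applied to $(w_n,1_{P^n_1},\dots,1_{P^n_m})$, with $m\to\infty$. It also holds for $O=\Omega\setminus\Gamma$ when $\Gamma$ is Borel and $\mathcal H(\Gamma)<\infty$, by exhausting $\Gamma$ with compact sets.

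**(T3)** [11, Theorem 2.3] Let $w\in GSBV^q(\Omega)$ and $\rho>0$. There are a Caccioppoli partition $\mathcal P$ and constants $b_j$ with $\mathcal H(\partial\mathcal P\setminus J_w)\le\rho$ and $\|w-\sum b_j1_{P_j}\|_\infty\le C\rho^{-1}\|\nabla w\|_1$.

**(T4)** [4, Theorem 1.1] For $u\in GSBD^p(\Omega)$, $p>1$, there are $u_n\in SBV^p\cap L^\infty$ with $\nabla u_n\in L^\infty$ such that $u_n\to u$ in measure, $e(u_n)\to e(u)$ in $L^p$, and $\mathcal H(J_{u_n}\triangle J_u)\to0$.

**(T5)** [2] For $u\in GSBD^2(\Omega)$ there are an infinitesimal rigid motion $a$ and a set $\omega\subset\Omega$ with $\mathcal H(\partial^*\omega)+|\omega|^{(d-1)/d}\le C\mathcal H(J_u)$ and
$$\|u-a\|_{L^2(\Omega\setminus\omega)}+\|\nabla u-\nabla a\|_{L^2(\Omega\setminus\omega)}\le C\|e(u)\|_2.$$

## 3. Rigidity in measure

Let $B$ be the unit ball. Let $\mathcal H_\infty(V)$ be the infimum of $\sum r_i^{d-1}$ over all covers of $V$ by balls. Integrating first with $x'-x$ fixed gives, for $g\ge0$,
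$$\big|\{(x,x')\in B^2:[x,x']\cap V\ne\emptyset\}\big|\le C\mathcal H_\infty(V),\qquad\iint_{B^2}\int_{[x,x']}g\le C\int_Bg.\tag{2}$$

Let $y\in GSBV^p(B)$ and $E=\int_Bf$. The map $y$ is absolutely continuous on almost every segment that misses $J_y$, and $|\nabla y\,\xi|\le1+f$ for unit vectors $\xi$. By (2), for $t>0$,
$$|y(x)-y(x')|\le|x-x'|+tE\tag{3}$$
outside a set of pairs of measure at most $C(\mathcal H(J_y)+1/t)$.

By Fubini's theorem and scaling, for every $\delta>0$ there are therefore $\eta_0,K_0$ with the following property. If $y$ is defined on a ball $B'$ of radius $r$ and $\mathcal H(J_y\cap B')\le\eta_0r^{d-1}$, then for some $b\in\mathbb R^d$,
$$|y-b|\le K_0r(1+f_{B'})\quad\text{outside a fraction $\delta$ of }B'.\tag{4}$$
Using rigid motions instead of constants removes the term $1$.

**Proposition 5.** For every $\delta\in(0,1)$ there are $\eta_1,K>0$ with the following property. If $B'$ has radius $r$, $y\in GSBV^p(B')$ and $\mathcal H(J_y)\le\eta_1r^{d-1}$, then some rigid motion $a$ satisfies $|y-a|\le Krf_{B'}$ outside a fraction $\delta$ of $B'$.

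*Proof.* By scaling, take $B'=B$. If the claim fails, there are $y_n$ with $\mathcal H(J_{y_n})\to0$ for which no rigid motion satisfies $|y_n-a|\le nE_n$ outside a fraction $\delta$ of $B$. Testing with $a=x+b$ in (4) shows that $E_n\to0$.

We drop the index $n$; constants will not depend on it. Fix concentric balls $B_1\Subset B_2\Subset B_3\Subset B$ with $|B\setminus B_1|<\delta|B|/2$.

**Step 1: filling the cores.** Take $\eta_0,K_0$ from (4) for the fraction $2^{-d-2}$, and put $U=U_{\eta_0}(J_y)$. By (1), $\mathcal H_\infty(U)+|U|\to0$. Let $A$ be the set of approximate continuity points $x\in B_3\setminus U$ of $y$ with $Mf(x)\le1$. Then $|B_3\setminus(A\cup U)|\le CE$.

For $x\in A$ and $r\le r_0:=\operatorname{dist}(B_3,\partial B)$, estimate (4) on $B(x,r)$ gives a vector $b_{x,r}$. Comparing at a point that is exceptional for neither ball gives $|b_{x,r}-b_{x,r/2}|\le3K_0r$. By approximate continuity, $|b_{x,r}-y(x)|\le6K_0r$. In the same way, $|b_{x,r}-b_{x',r}|\le4K_0r$ if $x,x'\in A$ and $r=2|x-x'|\le r_0$. Hence
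$$|y(x)-y(x')|\le32K_0|x-x'|\qquad\text{for }x,x'\in A,\ |x-x'|\le r_0/2.$$
Since $|B_3\setminus A|\to0$, for large $n$ any two points of $A$ are joined by a bounded number of such steps. So $y|_A$ has an extension $v:\mathbb R^d\to\mathbb R^d$ with bounded Lipschitz constant.

The function $g=\operatorname{dist}(\nabla v,SO(d))$ is bounded and equals $f$ a.e. on $A$. Therefore
$$\int_{B_3\setminus U}g\le CE,\qquad\int_{B_3}g\to0.\tag{5}$$
By (T1) and the Lipschitz bound, after composing $y$ and $v$ with a rigid motion we may assume that $v\to\mathrm{id}$ uniformly on $\overline{B_3}$. For large $n$, we then have $v(B_1)\subset B_2$ and $\deg(v,B_3,\cdot)=1$ on $B_2$.

**Step 2: slicing the inverse.** For a.e. $z\in B_2$, define
$$w(z)=\sum_{x\in B_3,\ v(x)=z}x\,\operatorname{sgn}\det\nabla v(x).$$
By the area formula, $w\in L^1(B_2)$. Let $\varphi\in C_c^\infty(B_2)$, and let $e,\xi$ be unit vectors. The divergence form of the Jacobian is
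$$\operatorname{div}\big(\varphi(v)\operatorname{adj}(\nabla v)\xi\big)=(\partial_\xi\varphi)(v)\det\nabla v\quad\text{in }\mathcal D'(B_3).$$
The function $\varphi(v)$ has compact support in $B_3$, so we may test with $e\cdot x$. The area and degree formulas give
$$-\int_{B_2}(e\cdot w)\,\partial_\xi\varphi=\int_{B_3}\varphi(v)\,e\cdot\operatorname{adj}(\nabla v)\xi,\qquad\int_{B_3}\varphi(v)\det\nabla v=\int_{B_2}\varphi.$$
Since $\nabla v$ is bounded, $|\operatorname{adj}(\nabla v)\xi|\le\det\nabla v+Cg$. Let $\sigma$ be the push-forward of $g1_{B_3}dx$ under $v$. Taking for $\varphi$ a translated mollifier $\rho_s\ge0$ of radius $s$, we obtain
$$|\partial_\xi(w*\rho_s)|\le1+C\,\sigma*\rho_s$$
at points of $B_2$ at distance greater than $s$ from $\partial B_2$.

Since $v$ is Lipschitz, there is an open set $V\supset v(U)$ with $\mathcal H_\infty(V)\to0$. By (5), $\sigma(V^c)\le CE$. On a segment that misses $V$, the function $\sigma*\rho_s$ depends only on the restriction of $\sigma$ to the closed $s$-neighbourhood of $V^c$. These neighbourhoods decrease to $V^c$ as $s\to0$. By (2) and Fatou's lemma,
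$$\iint_{\{(z,z')\in B_2^2:\ [z,z']\cap V=\emptyset\}}\big(|w(z)-w(z')|-|z-z'|\big)_+\le CE.$$
Put $t=\sqrt n\,E$. Using (2) again, we find that outside a set of pairs of measure $o(1)$,
$$|w(z)-w(z')|\le|z-z'|+t.\tag{6}$$

Let $N(z)\ge1$ be the number of preimages in $B_3$ of $z\in B_2$. Then
$$\int_{B_2}(N-1)\le\int_{B_3}(|\det\nabla v|-\det\nabla v)\le C\int_{B_3}g\to0.$$
Put $A'=\{x\in A\cap B_1:\det\nabla v(x)\ge\frac12,\ N(v(x))=1\}$. By the area formula, the points of $B_1$ with $\det\nabla v\ge\frac12$ and $N\circ v\ge2$ have measure at most $4\int_{B_2}(N-1)$. Together with (5), this gives $|B_1\setminus A'|\to0$.

On $A'$ we have $w\circ v=\mathrm{id}$. Also $|A'\cap v^{-1}(Z)|\le2|Z|$ for every Borel set $Z$. We may therefore pull (6) back by $v\times v$. Combining the result with (3), we obtain
$$x,x'\in A\quad\text{and}\quad\big|\,|y(x)-y(x')|-|x-x'|\,\big|\le t\tag{7}$$
for all $(x,x')\in B_1^2$ outside a set of measure $o(1)$.

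**Step 3: conclusion.** By Fubini's theorem, choose $x_0,\dots,x_d$ near the vertices of a fixed nondegenerate simplex in $B_1$ so that (7) holds for all pairs $(x_i,x_j)$, and for all pairs $(x_i,x)$ with $x$ outside a subset of $B_1$ of measure $o(1)$.

Define the matrix $F$ by $F(x_i-x_0)=y(x_i)-y(x_0)$. Then $F\to I$. The map $y=v$ is bounded on $A$, so squaring (7) and polarizing gives, for the points $x$ above,
$$F^TF=I+O(t),\qquad F^T(y(x)-y(x_0))=x-x_0+O(t).$$
Thus $F=R+O(t)$ with $R\in SO(d)$, and
$$|y(x)-y(x_0)-R(x-x_0)|\le C\sqrt n\,E.$$
For large $n$ this contradicts the choice of $y_n$. ∎

## 4. Proof of Theorem 2

We glue local rigid motions on a Whitney-type cover, as is done in the linear theory [2, 6]. The constant $\eta$ is fixed below. Let $G=\overline\Omega\setminus U_\eta(J_y)$. If $|G|=0$, take $v=a=\mathrm{id}$. Otherwise, for $0<s<\operatorname{diam}\Omega$, put
$$r(x)=\tfrac1{10}\max\{\operatorname{dist}(x,G),s\}.$$

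Choose a maximal family of points $x_i\in\overline\Omega$ for which the balls $B(x_i,r_i/4)$ are disjoint, where $r_i=r(x_i)$. Since $r$ is $\frac1{10}$-Lipschitz, the balls $B(x_i,r_i)$ cover $\overline\Omega$. The balls $\hat B_i=B(x_i,2r_i)$ have bounded overlap, and their radii are comparable when they meet. Let $(\varphi_i)$ be a partition of unity on $\overline\Omega$ subordinate to $(\hat B_i)$, with $|\nabla\varphi_i|\le C/r_i$.

Lipschitz domains satisfy the interior corkscrew and Harnack chain conditions. Hence there are $\Lambda=\Lambda(\Omega)$ and balls $B_i\subset\Omega\cap B(x_i,r_i)$ with the following property. Whenever $\hat B_i\cap\hat B_j\neq\emptyset$, the balls $B_i$ and $B_j$ are the ends of a chain of at most $\Lambda$ balls such that:

* each ball lies in $\Omega\cap B(x_i,\Lambda r_i)$ and has radius at least $r_i/\Lambda$;
* consecutive balls share at least a fraction $1/\Lambda$ of the volume of each.

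The chain lies in $B(z,(\Lambda+10)r_i)$ for some $z\in G$. So, for $\eta$ small, Proposition 5 applies to each of its balls with $\delta=1/(4\Lambda)$. Let $a_i$ be the rigid motion obtained for $B_i$. Applying (T0) along the chain gives
$$r_i^{-1}|a_i(x)-a_j(x)|+|\nabla a_i-\nabla a_j|\le C\,Mf(x)\qquad\text{for }x\in\hat B_i.$$

Put $v_s=\sum_j\varphi_ja_j$. On $\Omega\cap\hat B_i$ we have $\nabla v_s-\nabla a_i=\sum_j\nabla(\varphi_j(a_j-a_i))$. Hence $\operatorname{dist}(\nabla v_s,SO(d))\le C\,Mf$ in $\Omega$. By (T1) and the maximal theorem, $\|\nabla v_s-R_s\|_p\le C\|f\|_p$ for some rotation $R_s$.

Let $x\in G\cap\Omega$ be an approximate continuity point of $y$ with $Mf(x)<\infty$. If $\varphi_i(x)\ne0$, then $r_i\le s/8$ and $B_i\subset B(x,3r_i)$. As $s\to0$, there is therefore $x'\in B_i$ with $|y(x')-y(x)|=o(1)$ and $|y(x')-a_i(x')|\le Cs\,Mf(x)$. Since $a_i$ is 1-Lipschitz, it follows that $v_s(x)\to y(x)$.

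Because $|G|>0$, this convergence and Poincaré's inequality bound $v_s$ in $W^{1,p}$ along a sequence $s\to0$. A weak limit $v$ equals $y$ a.e. on $G$ and satisfies $\|\nabla v-R\|_p\le C\|f\|_p$ for some rotation $R$. Poincaré's inequality provides $b$. The statement is invariant under the rescaling $y\mapsto Ly(\cdot/L)$. ∎

## 5. Proof of Theorem 1

We may assume $q>1$. Fix exponents with
$$1/p<\beta<\gamma<1/q.$$
In Sections 5.1–5.3, $C$ depends only on $d$ and these exponents.

### 5.1 Good cubes

After a translation and dilation, assume $\Omega\subset(0,1)^d$. Extend $y$ by the identity outside $\Omega$, so that $f=0$ there. Put
$$\lambda=\|f\|_{L^p(\Omega)},\qquad L=\lceil\mathcal H(J_y)+\mathcal H(\partial\Omega)\rceil.$$
Replace $y$ by $Ly(\cdot/L)$, and call its jump set $J$. Then $\mathcal H(J)\le L^d$ and $\int f^p=\lambda^pL^d$. Define the measure
$$\mu(A)=\mathcal H(J\cap A)+\lambda^{-p}\int_Af^p,$$
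omitting the second term if $\lambda=0$. Its mass is at most $2L^d$.

Consider the half-open dyadic cubes in $[0,L)^d$. Those of side $\ell=2^{-j}$, $j\ge0$, have *generation* $j$. Write $3Q$ for the open concentric cube of side $3\ell$. Call $Q$ *good* if $\mu(3Q)\le\eta_*\ell^{d-1}$, and *bad* otherwise.

To choose $\eta_*$, let $\eta$ be the constant of Theorem 2 for cubes, and put $U_Q=U_\eta(J\cap3Q)$. By (1), we can take $\eta_*\le2^{1-d}\eta$ so small that $|U_Q|\le2^{-d-2}\ell^d$ for every good $Q$.

For good $Q$, Theorem 2 on $3Q$ gives a rigid motion $a_Q$, with rotation $R_Q$, such that
$$\int_{3Q\setminus U_Q}\big(|\nabla y-R_Q|^p+\ell^{-p}|y-a_Q|^p\big)\le C\lambda^p\ell^{d-1}.\tag{8}$$
Suppose $Q'$ is good, has side $\ell$ or $\ell/2$, and its closure meets that of $Q$. Then at least half of $Q'$ lies in the domains of integration in (8) for both $Q$ and $Q'$. Chebyshev's inequality and (T0) give
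$$\ell\,|R_Q-R_{Q'}|+\sup_{3Q}|a_Q-a_{Q'}|\le C\lambda\ell^{1-1/p}.\tag{9}$$
Now suppose $Q'\subset Q$ has any side $\ell'$, and all dyadic cubes from $Q'$ up to $Q$ are good. Summing (9) gives
$$|R_Q-R_{Q'}|\le C\lambda(\ell')^{-1/p},\qquad\sup_{Q'}|a_Q-a_{Q'}|\le C\lambda\ell^{1-1/p}.\tag{10}$$

Call a cube *marked* if it has generation $0$ or its parent is bad. By bounded overlap,
$$\#\{\text{bad or marked cubes of generation }j\}\le CL^d2^{j(d-1)}.\tag{11}$$
These cubes have total volume at most $CL^d2^{-j}$. So for a.e. $x$ there is a least $k(x)\ge0$ such that all cubes of generation at least $k(x)$ containing $x$ are good. The cube $Q(x)\ni x$ of generation $k(x)$ is marked. Hence
$$|\{k=j\}|\le CL^d2^{-j}.\tag{12}$$

We claim that $x\notin U_{Q(x)}$. For $r\le2^{-k(x)}$, the ball $B(x,r)$ lies in $3Q'$ for a good cube $Q'$ of side less than $2r$. For larger $r$, use the goodness of $Q(x)$ itself. This proves the claim.

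Put $R(x)=R_{Q(x)}$. By (8) and (11), $\int_{\{k=j\}}|\nabla y-R|^p\le C\lambda^pL^d$ for each $j$. Hölder's inequality and (12) then give
$$\int_{(0,L)^d}|\nabla y-R|^q\le C\lambda^qL^d\sum_j2^{-j(1-q/p)}\le C\lambda^qL^d.\tag{13}$$
The field $R$ may have far too large a jump set. The next proposition corrects this.

**Proposition 6.** There is $C_1$, depending only on $d$, the exponents and $\theta$, with the following property. For each $m\ge0$ there is $\Psi_m\in SBV((0,L)^d;SO(d))$, taking finitely many values, such that
$$\mathcal H(J_{\Psi_m}\setminus J)\le\frac{\theta L^d}{(m+2)^2},\qquad|\Psi_m-R|\le C_1\lambda2^{\gamma m}\ \text{ a.e. on }\{k\le m\}.$$

Its proof occupies Sections 5.2 and 5.3.

### 5.2 A weighted graph

Fix $n>m$. For a constant $\kappa\ge1$ to be chosen in terms of $\theta$, put
$$N_j=\kappa(m+j+2)^3,\qquad D_j=\sqrt d\sum_{i\ge j}N_i2^{-i}\le CN_j2^{-j}.$$
We shall use that $N_j\le N_k(1+j-k)^3$ for $j\ge k$, and that $\sum_j1/N_j\le1$.

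**Forbidden cubes.** Call a pair $(S,S')$ of good cubes of the same generation $j\le n$ *close* if at least one of them is marked and $\operatorname{dist}(S,S')\le D_j$. By (11), there are at most $CL^d2^{j(d-1)}N_j^d$ close pairs of generation $j$. For each, define
$$Z(S,S')=\big\{z:\ \operatorname{dist}(z,S)\le D_j,\ \ |a_S(z)-a_{S'}(z)|<N_j^{-2d}2^{-j}|R_S-R_{S'}|\big\}.$$
Let $s_j$ be the largest power of $2$ not exceeding $N_j^{-2d}2^{-j}$. Declare *forbidden* every dyadic cube of side $s_j$ whose closure meets $Z(S,S')$.

The eigenvalues of a rotation that differ from $1$ occur in conjugate pairs, with $-1$ having even multiplicity. So the two largest singular values of $R_S-R_{S'}$ are equal. It follows that $Z(S,S')$ is empty or lies within distance $Cs_j$ of an affine subspace of dimension $d-2$. The forbidden cubes of one pair therefore have total perimeter at most
$$C(N_j2^{-j})^{d-2}s_j\le CN_j^{-d-2}2^{-j(d-1)}.$$
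The sum over all close pairs of generation $j$ is at most $CL^dN_j^{-2}$.

**The graph.** A *cell* is a dyadic cube of side $s_n$ contained in a good cube of generation $n$. For a cell $c$, let $c^j$ be its ancestor of generation $j$. Let $k(c)$ be the least $k$ such that $c^k,\dots,c^n$ are all good. The marked cube $c^{k(c)}$ is the *top* of $c$. Two cells are joined by an edge if they share a $(d-1)$-dimensional face.

Give weight $1/N_j$ to each marked cube of generation $j\le n$, and weight $1$ to each forbidden cube. The weights are added if a cube is of both kinds. The *length* of an edge is the total weight of the cubes that contain exactly one of its two cells. By (11) and the perimeter estimate above,
$$\sum_{\text{edges }e}\operatorname{length}(e)\,s_n^{d-1}\le CL^d\sum_j\frac1{N_j}\le\frac{CL^d}{\kappa(m+2)^2}.\tag{14}$$

**Lemma 7.** Suppose two cells with $k(\cdot)\le m$ are joined by a path of length less than $1$. Then the rotations of their tops differ by at most $T:=C_2\lambda2^{\gamma m}$, where $C_2$ depends only on $d$, the exponents and $\kappa$.

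*Proof.* **Step 1: a chain of tops.** Let $Q_1$ be the top of the first cell. Given $Q_i$, let $c_i$ be the last cell on the path with top $Q_i$. If the path does not end there, let $c_i'$ be the next cell and let $Q_{i+1}$ be its top. This produces distinct marked cubes $Q_1,\dots,Q_s$, where $Q_s$ is the top of the final cell. Write $k_i$ for their generations and $R_i=R_{Q_i}$.

If the path meets more than one marked cube of generation $j$, it crosses the boundary of each of them. Its length is less than $1$, so
$$\#\{i:k_i=j\}\le N_j\quad\text{for every }j.\tag{15}$$

Let $x_i$ be the centre of the common face of $c_i$ and $c_i'$, and put $Y_i=a_{(c_i)^n}(x_i)$. By (9) and (10),
$$|a_{c^j}(x_i)-Y_i|\le C\lambda2^{-j(1-1/p)}\qquad\text{for }c\in\{c_i,c_i'\},\ k(c)\le j\le n.\tag{16}$$
For $1<g<s$, both $c'_{g-1}$ and $c_g$ have top $Q_g$. Hence
$$|x_g-x_{g-1}|\le\sqrt d\,2^{-k_g},\qquad|Y_g-Y_{g-1}-R_g(x_g-x_{g-1})|\le C\lambda2^{-k_g(1-1/p)}.\tag{17}$$

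**Step 2: crossing a valley.** An interval of indices $V=[i,l]$, $i<l$, has *level* $k(V)=\max\{k_i,k_l\}$. Call it a *valley* if $k_g>k(V)$ for all $i<g<l$. We show that for a valley of level $k$, and any $h$ with $i\le h<l$,
$$|R_i-R_l|\le CN_k^{2d+1}\Big(\lambda2^{k/p}+\sum_{i<g\le h}2^{k-k_g}|R_g-R_i|+\sum_{h<g<l}2^{k-k_g}|R_g-R_l|\Big).\tag{18}$$

Put $S=(c_i)^k$ and $S'=(c'_{l-1})^k$. Both cubes are good. One of them equals $Q_i$ or $Q_l$, so it is marked. By (15) and (17), the points $x_i,\dots,x_{l-1}$ lie within distance $D_k$ of $x_i\in\overline S$. Since $x_{l-1}\in\overline{S'}$, the pair $(S,S')$ is close.

Suppose $x_h\in Z(S,S')$. Then $c_h$ lies in a forbidden cube of side $s_k\le2^{-k}$. The path cannot cross the boundary of that cube, so it lies in a single cube of generation $k$. This forces $S=S'$ and $Z(S,S')=\emptyset$, a contradiction. Therefore
$$|R_S-R_{S'}|\le N_k^{2d}\,2^k\,|a_S(x_h)-a_{S'}(x_h)|.\tag{19}$$

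By (10), $|R_S-R_i|+|R_{S'}-R_l|\le C\lambda2^{k/p}$. We also have the identity
$$a_S(x_h)-Y_h=a_S(x_i)-Y_i+\sum_{i<g\le h}\big(R_S(x_g-x_{g-1})-(Y_g-Y_{g-1})\big).$$
Using (15)–(17), we obtain
$$|a_S(x_h)-Y_h|\le CN_k\lambda2^{-k(1-1/p)}+\sqrt d\sum_{i<g\le h}2^{-k_g}|R_g-R_i|.$$
Telescoping from $x_{l-1}$ gives the same bound for $a_{S'}(x_h)-Y_h$, with $R_l$ in place of $R_i$ and the sum over $h<g<l$. Inserting both bounds into (19) proves (18).

**Step 3: bisection.** For a valley $V=[i,l]$, put
$$\Delta(V)=2^{-\beta k(V)}|R_i-R_l|,\qquad\mathcal M(V)=\sum_{i<g<l}N_{k_g}^{-2}.$$
By (15), $\mathcal M(V)\le1$.

If $l=i+1$, take $h=i$; such a valley has no children. Otherwise choose $i<h<l$ to be a weighted median, so that the indices in $(i,h)$ and those in $(h,l)$ each contribute at most $\mathcal M(V)/2$. The *children* of $V$ are the valleys contained in $[i,h]$ or in $[h,l]$. Each child $V'$ has an endpoint in the interior of $V$. Consequently
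$$k(V')>k(V),\qquad\mathcal M(V')\le\tfrac12\mathcal M(V),\qquad\mathcal M(V)\ge N_{k(V')}^{-2}.\tag{20}$$

Let $\Delta^*$ be the maximum of $\Delta$ over the children, or $0$ if there are none. Take $i<g\le h$, and put $j=k_g$. The indices in $[i,g]$ of generation at most $j$ include $i$ and $g$. They split $[i,g]$ into children of level at most $j$. By (15), there are at most $(j+1)N_j\le N_j^2$ of these. Thus
$$|R_g-R_i|\le N_j^22^{\beta j}\Delta^*.$$
The same bound holds for $|R_g-R_l|$ when $h<g<l$. Since $\beta<1$, the two sums in (18) total at most
$$\sum_{j>k}N_j^3\,2^{k-j}2^{\beta j}\Delta^*\le CN_k^32^{\beta k}\Delta^*.$$
As $N_k\ge8$, we can absorb $C$ into a power of $N_k$. So there is a constant $b$, depending only on $d$ and the exponents, such that
$$\Delta(V)\le N_{k(V)}^{\,b}\max\big\{\lambda2^{-(\beta-1/p)k(V)},\ \Delta^*\big\}.$$

Start from any valley $V_0$. Pass to a child attaining $\Delta^*$ for as long as the second entry of the maximum is strictly larger than the first. The process stops at some $V_t$, of level $k$. Since the levels increase,
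$$\Delta(V_0)\le\lambda\,N_k^{b(t+1)}\,2^{-(\beta-1/p)k}.$$
If $t\ge1$, then (20) gives $N_k^{-2}\le\mathcal M(V_{t-1})\le2^{1-t}$. Hence $t\le1+2\log_2N_k$ in every case. Using $N_k\le N_0(1+k)^3$ and $\beta>1/p$, we conclude that
$$\Delta(V_0)\le\lambda\sup_{k\ge0}\Big(e^{C\log^2N_k}\,2^{-(\beta-1/p)k}\Big)\le C\lambda\,e^{C\log^2N_0}.$$

Finally, $k_1,k_s\le m$. The indices of generation at most $m$ split $[1,s]$ into at most $N_m^2$ valleys of level at most $m$. Therefore
$$|R_1-R_s|\le C\lambda\,N_m^2\,e^{C\log^2N_0}\,2^{\beta m}\le C_2\lambda2^{\gamma m},$$
because $N_0\le N_m=\kappa(2m+2)^3$ and $\gamma>\beta$. ∎

### 5.3 Proof of Proposition 6

Consider the finite set of rotations $R_Q$ with $Q$ good and of generation at most $m$. Choose a maximal subset $\{\rho_\nu\}$ whose mutual distances exceed $T$. This choice does not depend on $n$.

Let $A_\nu$ be the set of cells with $k(c)\le m$ whose top has rotation within distance $T$ of $\rho_\nu$. Every cell with $k(c)\le m$ belongs to some $A_\nu$. Let $d_\nu\in[0,\infty]$ be the distance to $A_\nu$ in the weighted graph.

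If $d_\nu(c)<\frac12$ and $d_{\nu'}(c)<\frac12$, then Lemma 7 gives $|\rho_\nu-\rho_{\nu'}|\le3T$. By packing in $\mathbb R^{d\times d}$, each cell satisfies $d_\nu(c)<\frac12$ for at most $C$ indices $\nu$.

For $t\in(0,\frac12)$, let $E_\nu(t)$ be the union of the cells with $d_\nu<t$. An edge $e$ joins $E_\nu(t)$ to its complement only for $t$ in an interval of length at most $\operatorname{length}(e)$, and only for at most $C$ indices $\nu$. Averaging in $t$ and using (14), we find $t$ such that the faces of all these cut edges have total area at most $CL^d\kappa^{-1}(m+2)^{-2}$. Fix $\kappa$ so that this is at most $\theta L^d(m+2)^{-2}$.

Define $\Psi^n=\rho_\nu$ on $E_\nu(t)\setminus\bigcup_{\nu'<\nu}E_{\nu'}(t)$, and $\Psi^n=I$ elsewhere. If $k(x)\le m$, then $x$ lies in a cell with top $Q(x)$, and this cell lies in some $E_\nu(t)$. For every such $\nu$, Lemma 7 gives $|\rho_\nu-R(x)|\le2T$. Hence $|\Psi^n-R|\le2T$ on $\{k\le m\}$.

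The jump set of $\Psi^n$ lies in the cut faces and in the boundaries of the bad cubes of generation $n$. By (11), its area is bounded as $n\to\infty$. By (T2), a subsequence converges a.e. to a finitely valued $\Psi_m\in SBV$. It satisfies the required pointwise bound with $C_1=2C_2$.

Let $F\subset J_{\Psi_m}\setminus J$ be compact, and let $F_r$ be its open $r$-neighbourhood. For large $n$, the bad cubes of generation $n$ that meet $F_r$ have total perimeter at most $C\mu(F_{2r})$. By (T2),
$$\mathcal H(F)\le\theta L^d(m+2)^{-2}+C\mu(F_{2r}).$$
As $r\to0$, we have $\mu(F_{2r})\to\mu(F)$. This limit is zero, since $F\cap J=\emptyset$ and $|F|=0$. Taking the supremum over $F$ completes the proof. ∎

### 5.4 Combining the scales

We select one scale at each point by a rule borrowed from Lepski's method in statistics [18]. Put $T_m=C_1\lambda2^{\gamma m}$. Let $m(x)$ be the least $m$ such that
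$$|\Psi_m(x)-\Psi_l(x)|\le2T_l\quad\text{for all }l\ge m,$$
and set $\Psi(x)=\Psi_{m(x)}(x)$. By Proposition 6, $m(x)\le k(x)$ a.e. Taking $l=k(x)$ gives $|\Psi(x)-R(x)|\le3T_{k(x)}$. Since $\gamma q<1$, estimates (12) and (13) yield
$$\int_{(0,L)^d}|\nabla y-\Psi|^q\le C\lambda^qL^d\Big(1+C_1^q\sum_j2^{j(\gamma q-1)}\Big)\le C_\theta\lambda^qL^d.$$

Let $\Gamma=\bigcup_mJ_{\Psi_m}$. Then $\mathcal H(\Gamma\setminus J)\le\theta L^d$. Restricting the selection rule to indices $m,l\le m_0$ produces a function of $(\Psi_0,\dots,\Psi_{m_0})$. This is a finitely valued $SBV$ map that jumps only on $\Gamma$, and it converges a.e. to $\Psi$ as $m_0\to\infty$. By (T2), $\Psi\in SBV$, $\nabla\Psi=0$ and $\mathcal H(J_\Psi\setminus\Gamma)=0$. So the level sets of $\Psi$ form a Caccioppoli partition with boundary $J_\Psi$ [1, Theorem 4.23].

Scaling back and restricting to $\Omega$, we have
$$\mathcal H(J_\Psi\setminus J_y)\le\theta L,\qquad\|\nabla y-\Psi\|_{L^q(\Omega)}\le C_\theta\lambda.$$
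Apply (T3) with $\rho=\theta$ to the map $x\mapsto y(x)-\Psi(x)x$, whose approximate gradient is $\nabla y-\Psi$. On the common refinement $\mathcal P$ of the two partitions we obtain rigid motions with the required bounds. Moreover,
$$\mathcal H(\partial\mathcal P\setminus J_y)\le\theta(L+1)\le C(\Omega)\,\theta\,(1+\mathcal H(J_y)).$$
Renaming $\theta$ proves Theorem 1. ∎

## 6. Proof of Theorem 3

We may assume $q>1$. Take $u_n$ from (T4), and choose $t_n>0$ with $t_n(1+\|\nabla u_n\|_\infty^2)\to0$. Put $y_n=\mathrm{id}+t_nu_n$. Since $\operatorname{dist}(I+G,SO(d))=|\operatorname{sym}G|+O(|G|^2)$, we have
$$t_n^{-1}\|\operatorname{dist}(\nabla y_n,SO(d))\|_p\to\|e(u)\|_p.$$

Let $\mathcal P^n$ and $a_j^n$ be given by Theorem 1 for $y_n$, and put $w_n=t_n^{-1}(y_n-\sum_ja_j^n1_{P_j^n})$. By (T2) with $\Gamma=J_u$, a subsequence converges to a pair $(w,\mathcal P)$ with
$$\|w\|_\infty+\|\nabla w\|_q\le C\|e(u)\|_p,\qquad\mathcal H(\partial\mathcal P\setminus J_u)\le\theta(1+\mathcal H(J_u)).$$

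On $P_j^n$, the affine map $(a_j^n-\mathrm{id})/t_n$ equals $u_n-w_n$. If $|P_j|>0$, then by (T0) these maps converge to an affine map $a_j$ that equals $u-w$ on $P_j$. Its gradient is a limit of matrices $(R_j^n-I)/t_n$ with $R_j^n\in SO(d)$, so it is skew. ∎

## 7. Proof of Theorem 4

**Compactness and lower bound.** We may assume that $\mathcal E_{\varepsilon_n}(y_n)$ converges to a finite number $\mathcal E_*$. Fix $\theta>0$. Since $\mathcal H(J_{y_n})$ is bounded, Theorem 1 with $p=2$ and $q=3/2$ gives partitions with $\mathcal H(\partial\mathcal P^n\setminus J_{y_n})\le\theta$ and rigid motions $a_j^n$ such that
$$w_n=\varepsilon_n^{-1}\sum_j\big((a_j^n)^{-1}\circ y_n-\mathrm{id}\big)1_{P_j^n}$$
satisfies the hypotheses of (T2). Let $(w^\theta,\mathcal P^\theta)$ be a subsequential limit. Then
$$\mathcal H(J_{w^\theta}\cup\partial\mathcal P^\theta)\le\liminf\mathcal H(J_{y_n})+\theta.$$

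Put $F_n=I+\varepsilon_n\nabla w_n$, so that $W(\nabla y_n)=W(F_n)$. On the set $G_n=\{|\nabla w_n|\le\varepsilon_n^{-1/2}\}$, define
$$S_n=\varepsilon_n^{-1}\big((F_n^TF_n)^{1/2}-I\big)=e(w_n)+O(\varepsilon_n^{1/2}|\nabla w_n|),$$
and put $S_n=0$ elsewhere. Since $|\Omega\setminus G_n|\to0$ and $\nabla w_n$ is bounded in $L^{3/2}$, we have $S_n\rightharpoonup e(w^\theta)$ in $L^1$. Since $\varepsilon_n|S_n|\le\operatorname{dist}(F_n,SO(d))$, the sequence is bounded in $L^2$, so it converges weakly there too.

On $G_n$ we have $W(F_n)=W(I+\varepsilon_nS_n)$, and $\varepsilon_nS_n\to0$ uniformly. Taylor's formula and weak lower semicontinuity now give
$$\mathcal E(w^\theta,\mathcal P^\theta)\le\mathcal E_*+\theta.\tag{21}$$

Carry this out for $\theta=1/2,1/3,\dots$ along a diagonal subsequence. This produces a countable family of sequences $a=(a^n)$ of rigid motions. Pass to a further subsequence so that, for any two members $a,b$, the affine maps $\varepsilon_n^{-1}((a^n)^{-1}\circ b^n-\mathrm{id})$ either converge or diverge in norm. In the first case the limit is an infinitesimal rigid motion, and we call $a$ and $b$ equivalent.

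Let $P_a$ be the set where $\varepsilon_n^{-1}((a^n)^{-1}\circ y_n-\mathrm{id})$ converges pointwise.

* If $a$ and $b$ are equivalent, then $P_a=P_b$, and the two limits differ by an infinitesimal rigid motion.
* If $|P_a\cap P_b|>0$, then $a^n-b^n=O(\varepsilon_n)$ at $d+1$ affinely independent points, so $a$ and $b$ are equivalent.

Choose one representative in each class. Up to null sets, every piece of every $\mathcal P^\theta$ lies in one of the corresponding sets $P_a$. So those sets $P_a$ that have positive measure form a Caccioppoli partition $\mathcal P$, coarser than each $\mathcal P^\theta$. The pointwise limits define a function $u$ with $y_n\rightsquigarrow(u,\mathcal P)$.

The difference $u-w^\theta$ is an infinitesimal rigid motion on each piece of $\mathcal P^\theta$. It therefore belongs to $GSBD^2$, has zero strain, and jumps only on $\partial\mathcal P^\theta$. Thus $u\in GSBD^2(\Omega)$ and $\mathcal E(u,\mathcal P)\le\mathcal E(w^\theta,\mathcal P^\theta)$. By (21), $\mathcal E(u,\mathcal P)\le\mathcal E_*$. This proves assertion 1.

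For assertion 2, first pass to a subsequence along which the given convergence holds a.e. Add the given sequences of rigid motions to the family, and use them as representatives of their classes. The construction then returns the given pair $(u,\mathcal P)$.

**Upper bound.** Take $u_k$ from (T4), and choose distinct vectors $b_j$ in the unit ball. Put
$$y_n=\mathrm{id}+\varepsilon_nu_{k(n)}+\sqrt{\varepsilon_n}\sum_jb_j1_{P_j},\qquad a_j^n=\mathrm{id}+\sqrt{\varepsilon_n}\,b_j.$$
If $k(n)\to\infty$, then $y_n\rightsquigarrow(u,\mathcal P)$. Each $\nabla u_k$ is bounded, and $\mathbb C$ vanishes on skew matrices. So, if $k(n)$ grows slowly enough, Taylor's formula gives $\limsup\mathcal E_{\varepsilon_n}(y_n)\le\mathcal E(u,\mathcal P)$. With assertion 2, this proves assertion 3.

**Boundary conditions.** Suppose $y_n=\mathrm{id}+\varepsilon_ng$ on $D$, with bounded energies. In the compactness argument, add the constant sequence $\mathrm{id}$ to the family and use it as a representative. Then $D\subset P_{\mathrm{id}}$ and $u=g$ on $D$. Moreover $\mathcal E(u)\le\mathcal E(u,\mathcal P)\le\mathcal E_*$.

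Conversely, let $u\in GSBD^2(\Omega)$ equal $g$ on $D$, and take $u_k$ from (T4). On $D$, the function $u_k-g$ tends to zero in measure, its strain tends to zero in $L^2$, and the area of its jump set tends to zero. Apply (T5) on each of the finitely many components of $D$. The resulting infinitesimal rigid motions tend to zero by (T0). We obtain sets $\omega_k\subset D$, with volume and perimeter tending to zero, such that $\zeta_k=(u_k-g)1_{D\setminus\omega_k}$ satisfies
$$\|\zeta_k\|_{L^2(D)}+\|\nabla\zeta_k\|_{L^2(D)}+\mathcal H(J_{\zeta_k}\cap D)\to0.$$

Extend $\zeta_k$ to $\Omega$ by reflection in Lipschitz charts and a partition of unity. The extension has bounded gradient and no jump on $\partial D$, and the same three quantities tend to zero on $\Omega$.

Let $\tilde u_k=u_k-\zeta_k$ outside $\omega_k$, and $\tilde u_k=g$ on $\omega_k$. Then $\tilde u_k=g$ on $D$, $\nabla\tilde u_k\in L^\infty$, and $\limsup\mathcal E(\tilde u_k)\le\mathcal E(u)$. For each $k$, we have $\mathcal E_\varepsilon(\mathrm{id}+\varepsilon\tilde u_k)\to\mathcal E(\tilde u_k)$ as $\varepsilon\to0$. Hence the upper limit of the infima is at most $\mathcal E(u)$ for every admissible $u$. Applying the lower bound to almost minimizers proves assertion 4. ∎
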